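\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\FHomeo}{FHomeo}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Spaces of circles, torsion, and the large scale geometry\\ of Hofer's metric on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
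\maketitle

\begin{abstract}
We prove three results on the Hofer geometry of the two-sphere. (1) The space of equators contains a quasi-isometric copy of every separable metric space, and so does the Hamiltonian orbit of any embedded circle. In fact, the orbit of a circle under the kernel of Calabi over a disc is either bounded or universal in this sense, and we find the exact area at which the change occurs. (2) The kernel of Calabi over any nonempty proper open set contains elements of arbitrarily large Hofer norm whose squares have arbitrarily small norm. (3) The quotient of the group of area-preserving homeomorphisms by the finite energy homeomorphisms has torsion. It is therefore not isomorphic to $\R$, which answers a question of Cristofaro-Gardiner, Humili\`ere and Seyfaddini.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sp$ be the two-sphere with an area form of total area one, and let $d_H$ be Hofer's metric on $\Ham(\Sp)$. For a nonempty proper open set $U$, write $\Ham_U$ for the subgroup generated by Hamiltonians compactly supported in $U$, and $\Cal:\Ham_U\to\R$ for the Calabi homomorphism.

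Kapovich and Polterovich asked whether $\Ham(\Sp)$ is quasi-isometric to a line. The main theorem of Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS} shows that it is not: the kernel of $\Cal$ already contains quasi-flats of every finite dimension. At the same time, Polterovich and Shelukhin \cite{PS1} found infinite-dimensional flats. Their result implies that $\Ham(\Sp)$ is {\bf coarsely universal}, meaning that every separable metric space embeds in it quasi-isometrically.

All these flats are generated by functions of the height, so they move each embedded circle by a bounded amount. That the space of equators is unbounded at all was proved only recently, by Polterovich and Shelukhin \cite{PS2}, who embedded a line in it quasi-isometrically. This raises a Lagrangian version of the problem solved in \cite{CGHS,PS1}.

\begin{question}\label{q:circles}
Does the space of equators contain infinite-dimensional quasi-flats? What about circles enclosing other areas?
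\end{question}

It is also proved in \cite{CGHS} that the group $\Homeo_0(\Sp,\omega)$ of area and orientation preserving homeomorphisms is not simple. A proper normal subgroup is $\FHomeo(\Sp,\omega)$, the set of uniform limits of Hofer-bounded sequences in $\Ham(\Sp)$. The quotient is abelian and contains a copy of $\R$. The following was left open in \cite[Sec.~5.2]{CGHS}.

\begin{question}\label{q:homeo}
Is $\Homeo_0(\Sp,\omega)/\FHomeo(\Sp,\omega)$ isomorphic to $\R$ as an abstract group?
\end{question}

We answer both questions.

\subsection{The large-scale geometry of spaces of circles}

For a smoothly embedded circle $L\subset\Sp$, let $A(L)\ge\frac12$ be the area of its larger side. Its Hamiltonian orbit $\mathcal L(L)$ carries the metric
\[ d(L',L'')=\inf\{\|\varphi\| : \varphi(L')=L''\},\]
where $\|\cdot\|$ is the Hofer norm. The space of equators is the case $A(L)=\frac12$. Give $C_c^\infty((0,1))$ the supremum norm.

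\begin{theo}\label{t:main}
Let $L\subset\Sp$ be an embedded circle and let $U$ be the interior of a smoothly embedded closed disc.
\begin{enumerate}
\item[(a)] If $\area(U)\le A(L)$, the orbit of $L$ under $\Ham_U$ is bounded.
\item[(b)] If $\area(U)>A(L)$, there are $C\geq 1$ and a map $\Psi$ from $C_c^\infty((0,1))$ to the kernel of $\Cal:\Ham_U\to\R$ such that, for all $u,v$,
\[ \tfrac1C\|u-v\|_\infty-C\le d\big(\Psi(u)L,\Psi(v)L\big)\le d_H\big(\Psi(u),\Psi(v)\big)\le C\|u-v\|_\infty+C.\]
\end{enumerate}
\end{theo}

Part (a) is elementary and shows that the hypothesis of (b) is optimal. Part (b) gives an infinite-dimensional quasi-flat in the kernel of Calabi which survives evaluation on $L$.

\begin{corol}\label{c:universal}
For every embedded circle $L\subset\Sp$, the space $\mathcal L(L)$ is coarsely universal. The same holds for the orbit of any embedded circle in an open disc of finite area under the compactly supported Hamiltonian group of that disc.
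\end{corol}

\subsection{Torsion in the kernel of Calabi and in the homeomorphism group}

Theorem \ref{t:main} concerns large discs. Our next result holds over every open set, and it exhibits behaviour which cannot occur in a normed space.

\begin{theo}\label{t:torsion}
Let $U\subset \Sp$ be a nonempty proper open set. For all $R,\varepsilon>0$, the kernel of $\Cal:\Ham_U\to\R$ contains an element $\varphi$ with
\[\|\varphi\|=R\qquad\text{and}\qquad\|\varphi^2\|<\varepsilon.\]
\end{theo}

Thus every asymptotic cone of the kernel of Calabi, and of $\Ham(\Sp)$, has elements of order two. Homogeneous Hofer-Lipschitz invariants cannot detect these elements, since their values on $\varphi$ are $O(\varepsilon)$. An infinite product of such maps gives a negative answer to Question \ref{q:homeo}.

\begin{theo}\label{t:homeo}
The group $\Homeo_0(\Sp,\omega)/\FHomeo(\Sp,\omega)$ contains a $\Z/2$-vector space of dimension $2^{\aleph_0}$. So does the abelianization of $\Homeo_0(\Sp,\omega)$.
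\end{theo}

\subsection{A one-sided estimate}

Fix $k$ disjoint discs of equal area, filling most of the sphere. To a map $\varphi$ we attach a finite set $\B(\varphi)$ of mapping classes of the $k$-punctured sphere, one for each way in which $\varphi$ carries a configuration on the boundary circles to another. Let $c$ be the spectral invariant of these circles \cite{CGHMSS}. Our Floer-theoretic input is that, for a constant $\eta>0$,
\[ K\le H\quad\Longrightarrow\quad \eta\,\dist\big(\B(\varphi_H),\B(\varphi_K)\big)\le c(H)-c(K),\]
where distance is counted in half twists.

The right side may be small even when $H-K$ is large. We take for $H$ a generator of a power of a Dehn twist, and for $K$ a function lying under $H$ and nearly touching it along a family of horizontal circles. The position of these circles depends on the area of the discs, and varying that area recovers a supremum norm. To turn this into a distance between circles, we construct maps from the mapping class group to a free group which are homomorphisms up to bounded error.

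\subsection{Relationship with previous work}

The closest work is \cite{PS2}. Its Strip Lemma bounds the number of half twists separating two chords by a Hofer distance, for $k=4$. From it the authors deduce the unboundedness of the space of equators, and a bi-Lipschitz embedding in $\Ham(\Sp)$ of a free group with its conjugation-invariant norm. The estimate above is proved by their argument, stopped before the difference of spectral invariants is bounded by the Hofer norm. The new point is to retain this difference and compute it. Earlier relations between braids and Hofer energy are due to Morabito \cite{Mor} and Chen \cite{Chen}, among others. For large Lagrangian orbits in other settings, see \cite{Kha,Ush,Tri}; for another approach to equators, see \cite{ST}.

Our maps to free groups are noncommutative relatives of counting quasimorphisms (compare \cite{HO}), and they rest on the projections of \cite{BBF,BBFS}. The source of the torsion is a theorem of Kharlampovich and Myasnikov on commutator length \cite{KM1}; see also \cite{BIF}. The product over sub-braids in Proposition \ref{p:torsion} is modelled on the averaging of Gambaudo and Ghys \cite{GG}.

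\section{Preliminaries}

\subsection{Recollections}

We write $\varphi_H$ for the time-one map of $H:[0,1]\times\Sp\to\R$. The Hofer norm is $\|\varphi\|=\inf\int_0^1(\max H_t-\min H_t)\,dt$, over all $H$ with $\varphi_H=\varphi$, and $d_H(\varphi,\psi)=\|\varphi^{-1}\psi\|$. The height $z:\Sp\to[0,1]$ is normalized by $\area\{z\le r\}=r$, so that its flow is a rotation of period one. Two circles with the same value of $A$ are Hamiltonian isotopic.

Let $G=G_k$ be the orientation-preserving mapping class group of the sphere with a set $P=\{p_1,\dots,p_k\}$ of marked points, which may be permuted. Let $\nu(g)$ be the least number of half twists and inverse half twists with product $g$. This is a conjugation-invariant norm. For subsets of $G$, $\dist$ denotes the minimum of $\nu(g^{-1}h)$.

Let $\F$ be the free group on $s,t$, and let $\nu_\F(x)$ be the least number of conjugates of $s^{\pm1},t^{\pm1}$ with product $x$. It equals the least number of letters that must be deleted from any given word for $x$ to leave a word representing the identity \cite[Props.~2.1, 2.5]{BGKM}.

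Given a conjugation-invariant norm $\ell$ on $\F$, call $\Phi:G\to\F$ a {\bf coarse homomorphism} if $\ell\big(\Phi(g)\Phi(h)\Phi(gh)^{-1}\big)$ is bounded. Then $\Phi(1)$ and $\Phi(g)\Phi(g^{-1})$ have bounded norm, so $\Phi$ is bounded on each conjugacy class. All half twists are conjugate. Hence there is $C$ with
\begin{equation}\label{e:lip}
\ell(\Phi(g))\le C\nu(g)+C\qquad\text{for all }g\in G.
\end{equation}

\subsection{Chords and their mapping classes}

A {\bf disc system} is a collection of $k\ge4$ disjoint smooth closed discs $D_i$, with $p_i$ in the interior of $D_i$, all of the same area $\lambda\in(\frac1{k+1},\frac1k)$. We put
\[\eta=\eta(\lambda)=\frac{(k+1)\lambda-1}{2(k-1)}>0.\]

Choose disjoint open discs $N_i\supset D_i$. Let $\varphi$ be an orientation-preserving homeomorphism, and let $x$ be a $k$-point set such that both $x$ and $\varphi(x)$ meet every $N_i$. Choose homeomorphisms $f,f'$ compactly supported in $\bigcup N_i$ with $f(P)=x$ and $f'(P)=\varphi(x)$. By Alexander's trick, the class of $f'^{-1}\varphi f$ in $G$ does not depend on these choices. It is locally constant in $(\varphi,x)$ for the $C^0$ topology.

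We call $x$ a {\bf chord} of $\varphi$ if both $x$ and $\varphi(x)$ meet every $\partial D_i$. Let $\B(\varphi)\subset G$ be the set of classes of chords. It has the following properties.
\begin{enumerate}
\item[(B1)] If $W,W'$ are the identity on $\bigcup D_i$, then $\B(W)=\{[W]\}$ and $\B(W'\varphi W)=[W']\B(\varphi)[W]$.
\item[(B2)] If $\varphi_j\to\varphi$ uniformly, then $\B(\varphi_j)\subset\B(\varphi)$ for large $j$.
\item[(B3)] If $\varphi$ preserves a circle disjoint from $\bigcup D_i$, with isotopy class $\sigma$ in $\Sp\setminus P$, then $\B(\varphi)\subset\Stab(\sigma)$.
\end{enumerate}
For (B1), slide $x$ to $P$ inside the discs. For (B2), use local constancy and the compactness of $\prod\partial D_i$. For (B3), take the $N_i$ disjoint from the circle.

\subsection{Link spectral invariants}

The link $\bigcup\partial D_i$ is $\eta$-monotone in the sense of \cite{CGHMSS}. Let $c$ be $k$ times its link spectral invariant. By \cite[Thm.~1.13]{CGHMSS}, $c$ is subadditive, monotone in $H$, and continuous in the uniform norm, and $c(H+e)=c(H)+k\int_0^1e$ when $e$ depends only on time.

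The horizontal circles at heights
\begin{equation}\label{e:heights}
z_i(\lambda)=\lambda+(i-1)\frac{1-2\lambda}{k-1},\qquad 1\le i\le k,
\end{equation}
form a second $\eta$-monotone link with $k$ components. The two links have the same homogenized invariant \cite[Thm.~7.7]{CGHMSS}. So, for a function $h$ of the height, Lagrangian control gives $\lim_j c(jh)/j=\sum_i h(z_i(\lambda))$. Moreover $c(h)+c(-h)\le(k+1)\lambda<2$ by \cite[Sec.~7.3]{CGHMSS}. Applying subadditivity to $h$ and to $-h$, we get
\begin{equation}\label{e:control}
\sum_{i=1}^k h(z_i(\lambda))\le c(h)\le\sum_{i=1}^k h(z_i(\lambda))+2.
\end{equation}

We also need some features of the construction of $c$ in \cite[Sec.~6]{CGHMSS}. Let $\Delta\subset\operatorname{Sym}^k(\Sp)$ be the diagonal, and let $\mathbb T$ be the torus of configurations meeting every $\partial D_i$. One uses the Hamiltonian $\sum_iH_t(x_i)$, multiplied by a cut-off function with values in $[0,1]$ which vanishes near $\Delta$ and equals $1$ near the trace of $\mathbb T$ under the flow. The almost complex structures are standard near $\Delta$.

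For nondegenerate $H$, the Floer complex is generated by capped chords of $\varphi_H$. It is filtered by an action $\mathcal A_H$, in which the area of a cap is increased by $\eta$ times its intersection number with $\Delta$. The number $c(H)$ is the infimum of the levels of cycles representing the unit, which is a nonzero class.

The continuation map from $H$ to $K$ preserves the unit. It counts strips $u$ with boundary on $\mathbb T$ which are holomorphic near $\Delta$. If $H^\rho$, $\rho\in\R$, is the interpolating family of cut-off Hamiltonians, a strip from $\hat x$ to $\hat y$ satisfies
\begin{equation}\label{e:energy}
\mathcal A_K(\hat y)-\mathcal A_H(\hat x)=-E(u)+\iint(\partial_\rho H^\rho)(u)-\eta\,u\cdot\Delta,\qquad E(u)\ge0.
\end{equation}
This is the energy computation in \cite[Lem.~6.15]{CGHMSS}; see also \cite[Sec.~3.3]{PS2}.

\section{The invariants}

\subsection{The one-sided estimate}

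\begin{prop}\label{p:onesided}
Fix a disc system. If $K\le H$ and $\chi\in\Ham(\Sp)$, then the sets $\B(\varphi_H)$ and $\B(\varphi_K\chi)$ are nonempty, and
\[\eta\,\dist\big(\B(\varphi_H),\B(\varphi_K\chi)\big)\le c(H)-c(K)+k\|\chi\|.\]
\end{prop}

\begin{proof}
{\em Step 1: the case $\chi=\mathrm{id}$.} By (B2) and the continuity of $c$, we may assume that $H$ and $K$ are nondegenerate. Fix $\varepsilon>0$. Use the same cut-off function for both Hamiltonians, and interpolate monotonically. The integral in \eqref{e:energy} is then at most $\varepsilon$, even after a small perturbation for transversality.

Represent the unit for $H$ by a cycle whose generators have action at most $c(H)+\varepsilon$. Its image under continuation represents the unit for $K$, so it contains a generator $\hat y$ of action at least $c(K)-\varepsilon$. Some generator $\hat x$ of the first cycle is therefore joined to $\hat y$ by a strip $u$. By \eqref{e:energy},
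\[\eta\,u\cdot\Delta\le c(H)-c(K)+3\varepsilon.\]

Since $u$ is holomorphic near $\Delta$, its intersections with $\Delta$ are isolated and positive. A small perturbation turns them into exactly $u\cdot\Delta$ transverse intersections with the smooth part of $\Delta$. A meridian of this smooth part is a half twist. The two boundary paths of $u$ lie in $\mathbb T$, hence in the contractible set $\prod D_i$ of configurations. So the spherical braids traced by the two chords, closed up inside the discs, differ by $u\cdot\Delta$ half twists. Their images in $G$ are the classes of the chords. Now let $\varepsilon\to0$.

{\em Step 2: the general case.} Generate $\chi$ by a Hamiltonian $Q$ with $0\le Q_t\le e(t)$ and $\int e\le\|\chi\|+\varepsilon$. Then $K'_t=K_t+Q_t\circ(\varphi_K^t)^{-1}$ generates $\varphi_K\chi$, and $K\le K'\le H+e$. Apply Step 1 to $K'\le H+e$, and use $c(H+e)-c(K')\le c(H)-c(K)+k\int e$.
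\end{proof}

The case $H=K=0$, which for $k=4$ is in \cite{PS2}, reads
\begin{equation}\label{e:strip}
\B(\chi)\subset\{g\}\quad\Longrightarrow\quad\eta\,\nu(g)\le k\|\chi\|.
\end{equation}

\subsection{Reading a word from a mapping class}\label{s:words}

Let $k=2n$. Curves are now essential simple closed curves in $\Sp\setminus P$, up to isotopy, and $T_\gamma$ is the Dehn twist about $\gamma$. Let $\mathcal H$ be the set of {\bf halving} curves, those with $n$ marked points on each side. Any two distinct halving curves intersect.

Each $\gamma\in\mathcal H$ has an annular curve graph \cite[Sec.~2.4]{MM}, whose vertices are arcs crossing the annular cover. The algebraic intersection number of two such arcs is antisymmetric and $G$-invariant. It is additive up to an error of $1$, and its absolute value is their distance up to an error of $1$.

Fix a finite filling set of curves $\mu$, and let $\mathbf Y=\mathcal H\sqcup G$. Here $\gamma\in\mathcal H$ stands for its annular curve graph and $g\in G$ for a one-point space. Curves project to $\gamma$ by annular projection, and $g$ projects as $g\mu$ does. These projections satisfy the axioms (P0)--(P4) of \cite{BBFS}, by Behrstock's inequality and the finiteness of the number of large projections; see \cite{Beh} and \cite[Sec.~5]{BBF}.

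By \cite[Thm.~4.1 and Lem.~4.13]{BBFS}, we can change them by a bounded amount into $G$-equivariant projections $\pi_Y$ with the following properties, for some $\theta$. Put $d_Y(X,Z)=\operatorname{diam}(\pi_Y(X)\cup\pi_Y(Z))$. Then $d_Y(X,X)\le\theta$; for given $X,Z$, only finitely many $Y$ have $d_Y(X,Z)>\theta$; and
\begin{equation}\label{e:rule}
d_Y(X,Z)>\theta\quad\Longrightarrow\quad\pi_X(Z)=\pi_X(Y)\ \text{ and }\ \pi_Z(X)=\pi_Z(Y).
\end{equation}

For $\gamma\in\mathcal H$, let $\tau_\gamma(X,Z)$ be the average of the largest and smallest intersection numbers of an arc of $\pi_\gamma(X)$ with an arc of $\pi_\gamma(Z)$. It depends only on these two sets. It is antisymmetric and $G$-invariant, and
\begin{equation}\label{e:add}
|\tau_\gamma|=d_\gamma+O(1),\qquad\tau_\gamma(X,Y)+\tau_\gamma(Y,Z)=\tau_\gamma(X,Z)+O(1).
\end{equation}
We choose signs so that $\tau_\gamma(X,T_\gamma^mX)=m+O(1)$.

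Fix $\Lambda$ much larger than $\theta$ and these errors. For $g,h\in G$, the {\bf path} from $g$ to $h$ is the finite set
\[\Gamma(g,h)=\{\gamma\in\mathcal H:d_\gamma(g,h)>\Lambda\},\]
in which $\gamma$ is given the {\bf weight} $\tau_\gamma(g,h)$. By \cite[Lem.~2.2 and Prop.~2.3]{BBFS}, it is totally ordered by
\begin{equation}\label{e:order}
\gamma<\delta\iff d_\gamma(g,\delta)>\theta\iff d_\delta(\gamma,h)>\theta.
\end{equation}
Moreover, if $g$ and $h$ are added as least and greatest elements, then $X<\gamma<Z$ implies $d_\gamma(X,Z)=d_\gamma(g,h)$. Exchanging $g$ and $h$ reverses the order and negates the weights.

The next lemma is a version of \cite[Lem.~3.6]{BBFS} with weights.

\begin{lemma}\label{l:tripod}
Let $g_0,g_1,g_2\in G$. Let $Q_i$ be the longest common initial segment, weights included, of the two paths from $g_i$ to the other two elements. A curve of $Q_i$ does not lie on the path joining the other two elements. Furthermore, $\Gamma(g_i,g_j)$ consists of $Q_i$, then at most two {\bf central} curves, then $Q_j$ reversed.
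\end{lemma}

\begin{proof}
If $\gamma\in Q_0$, then $\tau_\gamma(g_1,g_2)=O(1)$ by \eqref{e:add}. This proves the first claim and shows that the $Q_i$ are disjoint.

For $\gamma\in\mathcal H$, put $S_\gamma=\{\delta:d_\delta(g_0,\gamma)>\Lambda\}$. Suppose that $h\in G$ satisfies $d_\gamma(g_0,h)>\theta$. We claim that $S_\gamma$ is an initial segment of $\Gamma(g_0,h)$, with order and weights independent of $h$.

Let $\delta\in S_\gamma$. By \eqref{e:rule}, $\pi_\gamma(\delta)=\pi_\gamma(g_0)$. Hence $d_\gamma(\delta,h)>\theta$, and so $\pi_\delta(h)=\pi_\delta(\gamma)$. Thus $\delta\in\Gamma(g_0,h)$, with weight $\tau_\delta(g_0,\gamma)$. The order is independent of $h$ by \eqref{e:order}. If $\delta'<\delta$ in $\Gamma(g_0,h)$, then $d_\delta(\delta',h)>\theta$. So $\delta'\ne\gamma$ and $d_\delta(\delta',\gamma)>\theta$. This gives $\pi_{\delta'}(\gamma)=\pi_{\delta'}(\delta)=\pi_{\delta'}(h)$, so $\delta'\in S_\gamma$. The claim follows.

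Now let $\gamma\in\Gamma(g_0,g_1)$. By \eqref{e:rule} and \eqref{e:order}, its predecessors lie in $S_\gamma$. At least one of $d_\gamma(g_0,g_2)$ and $d_\gamma(g_1,g_2)$ exceeds $\theta$. In the first case the claim shows that all predecessors of $\gamma$ lie in $Q_0$. In the second, symmetrically, all its successors lie in $Q_1$. If three curves of the path were outside $Q_0\cup Q_1$, the middle one would contradict this.
\end{proof}

Fix a number $M'>0$. Call an entry of a path {\bf heavy} if its weight $\tau$ satisfies $|\tau|>M'$, and {\bf light} otherwise. Label a heavy entry by $t^{[\tau]}$, where $[\cdot]$ rounds towards zero. A {\bf labelling rule} assigns to each light entry a label in $\{1,s^{\pm1},t^{\pm1}\}$. We require this label to depend only on the entry, its weight and its immediate neighbours, to be $G$-invariant, and to be inverted when the path is reversed. Let $\Phi(g,h)\in\F$ be the ordered product of the labels along $\Gamma(g,h)$, and let $\Phi(g)=\Phi(1,g)$.

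\begin{lemma}\label{l:coarse}
For any labelling rule, $\Phi:G\to(\F,\nu_\F)$ is a coarse homomorphism.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:tripod} to $(g_0,g_1,g_2)=(1,g,gh)$. An entry of $Q_i$ has the same label in both paths from $g_i$, unless it is the last one and is light. Let $q_i$ be the product of the labels along $Q_i$, with this exception omitted. Then $\Phi(g_i,g_j)$ is obtained from $q_it^{e_{ij}}q_j^{-1}$ by inserting at most four letters, where $e_{ij}$ is the sum of the rounded weights of the heavy central entries. So
\[\Phi(g)\Phi(h)\Phi(gh)^{-1}=\Phi(g_0,g_1)\Phi(g_1,g_2)\Phi(g_2,g_0)\]
is within distance $12$ of a conjugate of $t^{e_{01}+e_{12}+e_{20}}$.

There are at most six central curves, and by Lemma \ref{l:tripod} none of them lies in any $Q_i$. The contribution of such a curve $\gamma$ to the exponent is therefore within $O(M'+\Lambda)$ of $\tau_\gamma(g_0,g_1)+\tau_\gamma(g_1,g_2)+\tau_\gamma(g_2,g_0)$. This sum is bounded by \eqref{e:add}.
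\end{proof}

We can compute the path of a product of large twists.

\begin{lemma}\label{l:twists}
For each finite $\mathcal S\subset\mathcal H$ there is $C_0$ such that the following holds for all large $\Lambda$. Let $\gamma_1,\dots,\gamma_r\in\mathcal S$ with $\gamma_i\ne\gamma_{i+1}$, and let $|m_i|>\Lambda+2C_0$. Put $g_0=1$ and $g_i=T_{\gamma_1}^{m_1}\cdots T_{\gamma_i}^{m_i}$. Then $\Gamma(1,g_r)$ is the sequence of curves $\delta_i=g_{i-1}\gamma_i$, and the weight of $\delta_i$ is within $C_0$ of $m_i$. Also $(\delta_i,\delta_{i+1})=g_i(\gamma_i,\gamma_{i+1})$.
\end{lemma}

\begin{proof}
Put $\gamma_0=\gamma_{r+1}=\delta_0=1\in G$ and $\delta_{r+1}=g_r$. The last assertion holds for $0\le i\le r$, because $T_{\gamma_i}$ fixes $\gamma_i$. Likewise
\[(\delta_{i-1},\delta_i,\delta_{i+1})=g_{i-1}(\gamma_{i-1},\gamma_i,T_{\gamma_i}^{m_i}\gamma_{i+1}).\]
Hence, for a suitable $C_0$, the number $\tau_{\delta_i}(\delta_{i-1},\delta_{i+1})$ is within $C_0$ of $m_i$, and $d_{\delta_i}(\delta_{i-1},\delta_{i+1})>\Lambda$.

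Induction using \eqref{e:rule}, starting from each end, gives $\pi_{\delta_i}(1)=\pi_{\delta_i}(\delta_{i-1})$ and $\pi_{\delta_i}(g_r)=\pi_{\delta_i}(\delta_{i+1})$. So the $\delta_i$ lie on the path, with the stated order and weights. Any other entry $\gamma$ would lie between some $\delta_i$ and $\delta_{i+1}$, giving $d_\gamma(\delta_i,\delta_{i+1})>\Lambda$. This is impossible for large $\Lambda$, since $(\delta_i,\delta_{i+1})$ is a translate of one of finitely many pairs.
\end{proof}

\subsection{Two estimates in the mapping class group}

The first estimate will give Theorem \ref{t:main}.

\begin{prop}\label{p:far}
Let $k=2n$ and $3\le l\le n$. Let $\sigma$ be a curve with $l$ marked points on one side, let $V$ be a disc containing exactly $k-l+1$ marked points, and let $\gamma\in\mathcal H$. There are a product $w$ of Dehn twists supported in $V$ and a constant $C$ such that
\[\min\big(|m|,\max(N,N')\big)\le C\,\nu\big(T_\gamma^m\,w^{N'}r\,w^{-N}\big)+C\]
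for all $m\in\Z$, all integers $N,N'\ge0$ and all $r\in\Stab(\sigma)$.
\end{prop}

\begin{proof}
Call a pair of curves {\bf blocking} if no curve in $G\sigma$ is disjoint from both. Here a curve counts as disjoint from itself. The disc $V$ contains more than $n$ marked points, so it contains a halving curve $\alpha$ which is not peripheral in $V$. Its image $\beta$ under a high power of a pseudo-Anosov map of $V$ is halving, and $\alpha,\beta$ fill $V$. A curve disjoint from both can be isotoped off $V$, so it has at most $l-1$ marked points on one side. Thus $(\alpha,\beta)$ is blocking.

Let $r\in\Stab(\sigma)$, and let $\delta\in\mathcal H$ cross $\sigma$. The annular projections of $\mu$ and $\sigma$ to $\delta$ are uniformly close. By equivariance, so are those of $r\mu$ and $r\sigma=\sigma$. Hence $d_\delta(1,r)$ is bounded independently of $r$ and $\delta$. Choose $\Lambda$ above this bound, and large enough for Lemma \ref{l:twists} with $\mathcal S=\{\alpha,\beta,\gamma\}$. Then every entry of $\Gamma(1,r)$ is disjoint from $\sigma$, so no two entries form a blocking pair.

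Choose an integer $M>\Lambda+2C_0$, and put $w=T_\alpha^MT_\beta^M$ and $M'=2M$. Label a light entry of weight $\tau$ by $s^{\operatorname{sign}\tau}$ if it forms a blocking pair with one of its neighbours, and by $1$ otherwise. The previous paragraph and Lemma \ref{l:twists} give
\[\Phi(r)=t^e\ \text{ for some }e\in\Z,\qquad\Phi(w^N)=s^{2N},\qquad\nu_\F\big(t^{-m}\Phi(T_\gamma^m)\big)=O(1).\]
By Lemma \ref{l:coarse} and \eqref{e:lip}, it remains to show that
\[\nu_\F\big(t^ms^{2N'}t^es^{-2N}\big)\ge\min\big(|m|,\max(N,N')\big).\]
Deleting fewer letters than this leaves a word $t^{m'}s^pt^{e'}s^{-q}$ with $m'\ne0$ and $(p,q)\ne(0,0)$. If it were trivial, abelianizing would give $p=q$ and $e'=-m'$. The word would then be the commutator of $t^{m'}$ and $s^p$, which is not trivial.
\end{proof}

The second estimate uses the following theorem of Kharlampovich and Myasnikov \cite[Thm.~3]{KM1}, where $\cl$ denotes commutator length. There are $x_j\in[\F,\F]$ with
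\begin{equation}\label{e:KM}
\cl(x_j)\to\infty\qquad\text{and}\qquad\cl(x_j^2)\le2.
\end{equation}
In this form it also follows from the fact that $\F$ has the same first-order theory as the non-orientable surface group $\langle a,b,c,d\mid[a,b][c,d]d^2\rangle$ \cite{Sela,KM2}. In that group $d^2$ is a product of two commutators, while $d$ is not a product of commutators. So for each $j$ there is $x_j\in\F$ whose square is a product of two commutators and which is not a product of $j$ commutators. It lies in $[\F,\F]$ because $\Z^2$ is torsion-free.

Let $V$ be a disc containing only the marked points $p_1,p_2,p_3$. Let $\alpha,\beta\subset V$ be standard curves enclosing $\{p_1,p_2\}$ and $\{p_2,p_3\}$. For an integer $M$, define a homomorphism $\iota_k:\F\to G_k$ by
\[\iota_k(s)=T_\alpha^{M}T_\beta^{6M}T_\alpha^{M},\qquad\iota_k(t)=T_\alpha^{2M}T_\beta^{8M}T_\alpha^{2M}.\]

\begin{prop}\label{p:torsion}
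There is $M$ such that, for every even $k\ge4$, we have $\nu(\iota_k(x_j))\to\infty$ as $j\to\infty$.
\end{prop}

\begin{proof}
{\em Step 1: four points.} For $k=4$ the curves $\alpha,\beta$ are halving. Take $\mathcal S=\{\alpha,\beta\}$ and $M>\Lambda+2C_0$ in Lemma \ref{l:twists}, and put $M'=9M$. Label a light entry of weight $\tau$ by $s^{\operatorname{sign}\tau}$ if $5M<|\tau|<7M$, by $t^{\operatorname{sign}\tau}$ if $7M<|\tau|<9M$, and by $1$ otherwise.

Substitute $\iota_4$ in a reduced word $x$ and merge adjacent powers of $T_\alpha$. Each resulting exponent of $T_\alpha$ is a nonzero multiple of $M$, of absolute value at most $4M$. So Lemma \ref{l:twists} gives $\Phi(\iota_4(x))=x$.

{\em Step 2: any even number of points.} Let $\ell$ be the word norm on $\F$ for the generating set consisting of all commutators and all conjugates of $s^{\pm1},t^{\pm1}$. It is conjugation-invariant, and $\ell\le\nu_\F$. A conjugate of a letter is that letter times a commutator, and there are finitely many words of each length. Hence an $\ell$-bounded subset of $[\F,\F]$ has bounded commutator length. In particular, $\ell(x_j)\to\infty$.

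For each four-point subset $S\subset P$, fix an orientation-preserving identification of $(\Sp,S)$ with the sphere of Step 1. When $S\supset\{p_1,p_2,p_3\}$, choose it to respect $\alpha$ and $\beta$. An element $g\in G_k$ maps $(\Sp,S)$ to $(\Sp,gS)$, so it defines $g_S\in G_4$. We have $(gh)_S=g_{hS}h_S$. Put
\[\Theta(g)=\prod_S\Phi(g_S),\]
in a fixed order. Exchanging two adjacent factors costs one commutator. So Lemma \ref{l:coarse} implies that $\Theta:G_k\to(\F,\ell)$ is a coarse homomorphism.

Let $g=\iota_k(x_j)$. For the $k-3$ sets $S$ containing $p_1,p_2,p_3$, we have $g_S=\iota_4(x_j)$. Any other $S$ has at most two points in $V$. The images of $T_\alpha$ and $T_\beta$ then commute, and $g_S=1$ because $x_j\in[\F,\F]$. Therefore
\[\Theta(g)=x_j^{k-3}=x_j\,(x_j^2)^{(k-4)/2}.\]
By \eqref{e:KM}, $\ell(\Theta(g))\ge\ell(x_j)-(k-4)$. The result follows from \eqref{e:lip}.
\end{proof}

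\section{Quasi-flats in spaces of circles}

If $L'\in\mathcal L(L)$, then $d(\varphi L,\varphi L')=d(L,L')$ for all $\varphi\in\Ham(\Sp)$. So, in proving Theorem \ref{t:main}, we may replace $L$ by any circle in its orbit.

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
We may take $L$ disjoint from $U$. It is then fixed by $\Ham_U$.
\end{proof}

\subsection{A family of Hamiltonians}

Suppose now that $\area(U)>A(L)$, and put $a=1-A(L)\le\frac12$. After conjugation, $U=\{z<b\}$ with $b>1-a$.

There are arbitrarily large even $k=2n$ with $(k+1)a\notin\Z$. Indeed, if $(k+1)a$ and $(k+3)a$ were both integers, then $a=\frac12$, which is absurd since $k+1$ is odd. Put $l=\lfloor(k+1)a\rfloor\le n$. Take $k$ so large that $l\ge3$ and $(k-l+1)/k<b$. Choose $\frac1{k+1}<\lambda_1<\lambda_0<\frac1k$ so close to $\frac1{k+1}$ that
\[l\lambda_0<a\qquad\text{and}\qquad(k-l)\lambda_0<1-a.\]

Place a disc $D_i$ of area $\lambda_0$ in each band $\{\frac{i-1}k<z<\frac ik\}$. By the last two inequalities, we may assume that $L$ misses these discs and has exactly $l$ of them on one side. Let $\sigma$ be its isotopy class. The curve $\gamma=\{z=\frac12\}$ is halving, and $V=\{z\le(k-l+1)/k\}$ lies in $U$. Let $w$ be given by Proposition \ref{p:far}. By twisting in thin annuli which avoid the discs, we represent $w$ by some $W\in\Ham_U$ equal to the identity on $\bigcup D_i$.

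For $\lambda\in J=[\lambda_1,\lambda_0]$, choose discs of area $\lambda$ inside the $D_i$, with the same marked points. Write $c_\lambda$ and $\B_\lambda$ for the invariants of this disc system.

Consider the heights \eqref{e:heights}. For $i\le n$, the function $z_i(\lambda)$ is affine and strictly increasing, and it maps $J$ into $(\frac i{k+1},\frac ik)$. These $n$ intervals are disjoint and lie below $\frac12$. For $i>n$ we have $z_i=1-z_{k+1-i}>\frac12$. Identify $(0,1)$ with the interior of $J$. For $u\in C_c^\infty(\operatorname{int}J)$, define a function of the height by
\[H_u(z_i(\lambda))=z_i(\lambda)\,u(\lambda)\qquad(1\le i\le n,\ \lambda\in J),\]
and $H_u=0$ elsewhere. It is smooth, supported in $U$ and linear in $u$, and $|H_u|\le\|u\|_\infty$.

\begin{lemma}\label{l:family}
Suppose that $u$ attains a positive maximum at $\lambda$, and let $m=\lceil u(\lambda)\rceil$. Then, for a suitable sign and every $\chi\in\Ham(\Sp)$,
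\[\dist\big(T_\gamma^{\pm m},\B_\lambda(\varphi_{H_u}\chi)\big)\le\frac{k(1+\|\chi\|)}{\eta(\lambda_1)}.\]
\end{lemma}

\begin{proof}
Choose $z'<\frac12$ above $D_1,\dots,D_n$ and above $z_n(J)$. Let $\kappa\ge0$ be a smooth function of the height with $\kappa(z)=z$ for $z\le z'$ and $\kappa(z)=0$ for $z\ge\frac12$. The map $\varphi_{m\kappa}$ is the identity outside the band $\{z'<z<\frac12\}$, across which its rotation number changes by $m$. So $\B_\lambda(\varphi_{m\kappa})=\{T_\gamma^{\pm m}\}$ by (B1).

We have $H_u\le m\kappa$, and \eqref{e:control} gives
\[c_\lambda(m\kappa)-c_\lambda(H_u)\le\sum_{i=1}^nz_i(\lambda)\big(m-u(\lambda)\big)+2\le\frac n2+2\le k.\]
Apply Proposition \ref{p:onesided}, and note that $\eta(\lambda)\ge\eta(\lambda_1)$.
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Theorem \ref{t:main}(b)]
Put $N(u)=\lceil\|u\|_\infty\rceil$. Let $(\xi^\rho)_{\rho\in\R}$ be an autonomous flow supported in a small disc in $U\setminus L$, with $\Cal(\xi^\rho)=\rho$. Define
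\[\Psi(u)=\varphi_{H_u}\circ W^{N(u)}\circ\xi^{\rho(u)},\qquad\rho(u)=-\Cal\big(\varphi_{H_u}W^{N(u)}\big).\]
Then $\Psi(u)$ lies in the kernel of Calabi, and $\Psi(u)L=\varphi_{H_u}W^{N(u)}L$.

Each of $\max|H_u-H_v|$, $|N(u)-N(v)|$ and $|\rho(u)-\rho(v)|$ is at most a constant times $\|u-v\|_\infty+1$. By bi-invariance, this gives the upper bound on $d_H(\Psi(u),\Psi(v))$. The middle inequality of the theorem holds by the definition of $d$.

For the lower bound, let $\delta=\|u-v\|_\infty>0$. After exchanging $u$ and $v$ if necessary, $u-v$ attains the value $\delta$ at some $\lambda$. Put $m=\lceil\delta\rceil$. Suppose that $\chi_0\Psi(u)L=\Psi(v)L$. Then
\[\psi=W^{-N(v)}\varphi_{H_v}^{-1}\,\chi_0\,\varphi_{H_u}W^{N(u)}\]
preserves $L$. The map $\chi=\varphi_{H_u}^{-1}\chi_0\varphi_{H_u}$ has the same norm as $\chi_0$. Since functions of the height Poisson commute,
\[\varphi_{H_{u-v}}\,\chi=W^{N(v)}\,\psi\,W^{-N(u)}.\]
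By (B1) and (B3), the set $\B_\lambda$ of this map lies in $w^{N(v)}\Stab(\sigma)\,w^{-N(u)}$. Lemma \ref{l:family}, applied to $u-v$, therefore provides $r\in\Stab(\sigma)$ with
\[\nu\big(T_\gamma^{\mp m}\,w^{N(v)}r\,w^{-N(u)}\big)\le\frac{k(1+\|\chi_0\|)}{\eta(\lambda_1)}.\]
Now $m\ge\delta$ and $\max(N(u),N(v))\ge\delta/2$. Proposition \ref{p:far} gives $\delta\le C'(1+\|\chi_0\|)$, with $C'$ independent of $u$, $v$ and $\chi_0$. Taking the infimum over $\chi_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:universal}]
By the Banach--Mazur theorem, every separable metric space embeds isometrically in $C_0((0,1))$. The subspace $C_c^\infty((0,1))$ is dense, so it is coarsely universal. The first claim now follows from Theorem \ref{t:main}(b).

For the second, complete the disc $U$ to a sphere by adding a cap of smaller area than that enclosed by $L$, and rescale. Then $\area(U)>A(L)$. The lower bound of Theorem \ref{t:main}(b) persists for the metric of the disc, which dominates that of the sphere. The upper bound was proved using only Hamiltonians supported in $U$.
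\end{proof}

\section{Torsion}

\subsection{Large elements with small squares}

\begin{lemma}\label{l:local}
Let $B\subset\Sp$ be an open disc and let $p\notin B$. There are a disc system avoiding $p$ and a homomorphism $\tilde\iota:\F\to\Ham_B$ such that every $\tilde\iota(x)$ is the identity on the discs of the system, and $\nu([\tilde\iota(x_j)])\to\infty$.
\end{lemma}

\begin{proof}
Choose an even $k\geq4$ with $3/k<\area(B)$, and a closed disc $V\subset B$ of area $3/k$. For $\lambda\in(\frac1{k+1},\frac1k)$, place three discs of area $\lambda$ in the interior of $V$, and $k-3$ more in the complement of $V\cup\{p\}$. Represent $T_\alpha$ and $T_\beta$ by area-preserving twists supported in $V$, away from the discs. The formulas defining $\iota_k$ then define a lift $\tilde\iota$, and Proposition \ref{p:torsion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:torsion}]
Choose a disc $B\subset U$ which is displaced by a map of norm less than $\varepsilon/8$. By the inequality of Eliashberg and Polterovich \cite{EP}, a commutator of two elements of $\Ham_B$ has norm at most four times that of the displacing map. So, by \eqref{e:KM}, any homomorphism $f:\F\to\Ham_B$ satisfies $\|f(x_j)^2\|<\varepsilon$. Also $\Cal(f(x_j))=0$, because $x_j\in[\F,\F]$.

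By Lemma \ref{l:local}, (B1) and \eqref{e:strip}, there is $j$ with $\|\tilde\iota(x_j)\|>R$. Join $\tilde\iota(s)$ and $\tilde\iota(t)$ to the identity by smooth isotopies in $\Ham_B$. This gives a path of homomorphisms $f$ from $\tilde\iota$ to the trivial one. The norm $\|f(x_j)\|$ varies continuously along this path, so it takes the value $R$.
\end{proof}

\subsection{Homeomorphisms of order two modulo finite energy}

\begin{proof}[Proof of Theorem \ref{t:homeo}]
{\em Step 1: the construction.} Fix a point $p$ and a small closed disc $O_0$ centred at $p$. Suppose that $O_{i-1}$ and $\varphi_1,\dots,\varphi_{i-1}$ have been chosen. Take an open disc $B_i\subset O_{i-1}$ whose closure misses $p$. Lemma \ref{l:local} gives a disc system $\mathbf D_i$ avoiding $p$, with constants $k_i$ and $\eta_i$. It also gives $\varphi_i\in\Ham_{B_i}$, equal to the identity on the discs of $\mathbf D_i$, such that $\varphi_i^2$ is a product of two commutators in $\Ham_{B_i}$ and
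\begin{equation}\label{e:choice}
\frac{\eta_i}{k_i}\,\nu([\varphi_i])>i+\sum_{j<i}\|\varphi_j\|.
\end{equation}
Finally, choose a closed disc $O_i\subset O_{i-1}$ centred at $p$, of radius less than $1/i$, which misses $\overline{B_i}$ and the discs of $\mathbf D_i$.

The $B_i$ are disjoint and shrink to $p$. So any infinite product of elements of the groups $\Ham_{B_i}$, one from each, converges uniformly to an element of $\Homeo_0(\Sp,\omega)$. For $S\subset\N$, put $\varphi_S=\prod_{i\in S}\varphi_i$. These maps commute, and each $\varphi_S^2$ is a product of two commutators of such infinite products. Hence $S\mapsto\varphi_S$ induces a homomorphism
\[(\Z/2)^{\N}\longrightarrow\Homeo_0(\Sp,\omega)^{\mathrm{ab}}\longrightarrow\Homeo_0(\Sp,\omega)/\FHomeo(\Sp,\omega).\]
The second arrow exists because $\FHomeo$ contains the commutator subgroup \cite{CGHS}.

{\em Step 2: the kernel.} Suppose that $\varphi_S\in\FHomeo(\Sp,\omega)$. Choose $\psi_q\in\Ham(\Sp)$ converging uniformly to $\varphi_S$, with $\|\psi_q\|\le E$ for all $q$. Let $i\in S$. The maps
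\[\chi_q=\Big(\prod_{j\in S,\,j<i}\varphi_j\Big)^{-1}\psi_q\]
have norm at most $E+\sum_{j<i}\|\varphi_j\|$. They converge uniformly to the product of $\varphi_i$ and a homeomorphism supported in $O_i$. This limit is the identity on the discs of $\mathbf D_i$, and its mapping class is $[\varphi_i]$ by Alexander's trick in $O_i$. By (B1) and (B2), $\B(\chi_q)\subset\{[\varphi_i]\}$ for large $q$. Comparing \eqref{e:strip} with \eqref{e:choice} gives $i<E$. So $S$ is finite.

The kernel of the composite homomorphism is thus countable. Its image, and the image of the first arrow, are $\Z/2$-vector spaces of cardinality $2^{\aleph_0}$.
\end{proof}

\subsection{Remarks on Hofer's geometry}

Every separable metric space now embeds quasi-isometrically in each of $\Ham(\Sp)$ and $\mathcal L(L)$, so no such space can distinguish them by embedding in one and not the other. This does not determine their quasi-isometry types. In particular, we do not know whether $\Ham(\Sp)$ is quasi-isometric to a normed space, or to the Hamiltonian group of another surface; the latter question is raised in \cite{CGHS}. The constant in Theorem \ref{t:main}(b) depends on $L$ and $U$, and we do not obtain an isometric embedding.

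We also do not know whether the quotient in Theorem \ref{t:homeo} has odd torsion. The same proof would give $3$-torsion from an analogue of \eqref{e:KM} for cubes, whose existence is posed as an open problem in \cite{BIF}.

\end{document}
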